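\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}
\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{conj}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{exa}[subsection]{Example}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bir}{\dashrightarrow}

\title{Singularities on the base of a log Calabi-Yau fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 MSC: 14E30, 14J17, 14J32, 14D06}

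\begin{document}

\begin{abstract}
Let $(X,B)$ be an $\epsilon$-lc pair and $f\colon X\to Z$ a contraction with $K_X+B\sim_\R 0/Z$. Shokurov's conjecture, proved by Birkar, bounds the singularities of $(Z,B_Z+M_Z)$ when the fibres are of Fano type. For other fibres it fails because of multiple fibres. We show that this is the only obstruction. With no assumption on the fibres, every divisor $D$ over $Z$ has log discrepancy at least $c\,\epsilon^{2^r}/\mu(D)$. Here $c$ depends only on the relative dimension, $r$ is the dimension of the rationally connected part of the fibres, and $\mu(D)$ is a birational invariant. For $D$ on $Z$, this invariant is at most a constant times the smallest multiplicity in the fibre over $D$. The bound is optimal up to the value of $c$.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$ throughout. A \emph{log Calabi-Yau fibration} is a klt pair $(X,B)$ together with a contraction $f\colon X\to Z$ such that $K_X+B\sim_\R 0/Z$. Adjunction gives
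$$
K_X+B\sim_\R f^*(K_Z+B_Z+M_Z)
$$
with a discriminant part $B_Z$ and a moduli part $M_Z$. To use such a fibration in an induction on dimension, one needs to control the singularities of the base. Extending a conjecture of M$^{\rm c}$Kernan on Mori fibre spaces, Shokurov predicted the following.

\begin{conj}\label{c-sh}
For each $d$ and $\epsilon>0$ there is $\delta>0$ with this property. If $(X,B)\to Z$ is an $\epsilon$-lc log Calabi-Yau fibration whose general fibres $F$ have dimension $d$ and are of Fano type, then $(Z,B_Z+M_Z)$ is $\delta$-lc for some choice of $M_Z\ge 0$.
\end{conj}

Birkar proved this first when the couples $(F,\Supp B_F)$ are bounded \cite[Theorem 1.3]{B16}, and later in general \cite[Theorem 1.1]{B23}. The dependence of $\delta$ on $\epsilon$ was studied in the toric case by Alexeev and Borisov \cite{AB} and by Chen \cite{C23}, who found the optimal order $\epsilon^{2^d}$. Chen also treated $d=1$ \cite{C22}. Bie, Du and Yu \cite{BDY} obtained a relative estimate of order $\epsilon^{2^d}$ for non-toric Fano fibres on the way to their volume bound.

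Much less is known for other fibres. Birkar \cite{B23} allows them if $X$ carries an integral divisor whose restriction to $F$ is big with volume at most $v$, and then $\delta$ depends on $v$. There is no universal $v$ even for K3 fibres. Moreover, one cannot simply delete the Fano type assumption from Conjecture \ref{c-sh}: a fibre of type $_mI_0$ on a smooth elliptic surface gives the coefficient $1-\frac1m$ in $B_Z$.

Our main result assumes nothing about the fibres, and says that multiple fibres are the only thing that can go wrong. Let $X\bir W$ be the maximal rationally connected (MRC) fibration of $X$ over $Z$, and put
$$
r=\dim X-\dim W.
$$
The generic fibre of $W\to Z$ has Kodaira dimension zero, so it has an essential skeleton at each prime divisor $D$ over $Z$. We call the smallest multiplicity of a divisor in this skeleton the \emph{essential multiplicity} $\mu(D)$; see \ref{s-mu}. It depends only on $D$ and the extension $\C(X)/\C(Z)$. It is $m$ for a fibre of type $_mI_0$, and it is always $1$ if $F$ is rationally connected.

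\begin{thm}\label{t-main}
For each integer $d\ge 0$ there is a real number $c>0$, depending only on $d$, with the following property. Let $\epsilon\in(0,1]$, let $(X,B)$ be a pair, and let $f\colon X\to Z$ be a contraction such that
\begin{itemize}
\item $(X,B)$ is $\epsilon$-lc and $\dim X-\dim Z=d$,
\item $K_X+B\sim_\R 0/Z$.
\end{itemize}
Then:
\begin{enumerate}
\item The moduli part has a representative $M_Z\ge 0$ such that, for every prime divisor $D$ over $Z$,
$$
a(D,Z,B_Z+M_Z)\ \ge\ \frac{c\,\epsilon^{2^r}}{\mu(D)}.
$$
\item If a prime divisor $E$ over $X$ with $a(E,X,B)\le 1$ lies over $D$ with multiplicity $m$, then $\mu(D)\le m/c$.
\end{enumerate}
\end{thm}

For rationally connected fibres, (1) says that $(Z,B_Z+M_Z)$ is $c\,\epsilon^{2^d}$-lc, which contains Conjecture \ref{c-sh}. We claim no novelty for the exponent in the Fano type case. The point is the passage to arbitrary fibres. There (2) applies to every component of $f^*D$ dominating $D$, and gives a statement in which $\mu$ does not appear.

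\begin{cor}\label{c-fibres}
There is $c'>0$, depending only on $d$, such that the following holds in the setting of Theorem \ref{t-main}. Let $D$ be a prime divisor on $Z$. Write $f^*D=\sum m_iE_i$ over the generic point of $D$, and put $m=\min m_i$. If $1-t$ is the coefficient of $D$ in $B_Z$, then
$$
\frac{c'\epsilon^{2^r}}{m}\le t\le \frac1m
\qquad\text{and}\qquad
\frac{m_i}{m}\le \frac{1}{c'\epsilon^{2^r}}\quad\text{for all } i.
$$
\end{cor}

So a single reduced component bounds the discriminant coefficient and all the other multiplicities. This applies, for example, whenever $X$ is smooth, $Z$ is a curve and $f$ has a section. It extends to all dimensions a feature of Kodaira's table of elliptic fibres, where $m_i/m\le 6$.

Example \ref{e-sharp} shows that the lower bounds in the theorem and the corollary are optimal up to the constant, for all $0\le r\le d$. Remark \ref{r-necessary} shows that the factor $\mu(D)$ is needed for every $W$ and every $D$. Remark \ref{r-open} states a question that we leave open.

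Under the boundedness assumption of \cite{B16}, the same method gives a linear bound.

\begin{thm}\label{t-linear}
In the setting of Theorem \ref{t-main}, assume that $B_F$ is big and $\vol(\Supp B_F)\le v$ for the general fibres $F$. Then $(Z,B_Z+M_Z)$ is $c''\epsilon$-lc for some $M_Z\ge0$, where $c''>0$ depends only on $d,v$. In particular, \cite[Theorem 1.3]{B16} holds with $\delta$ linear in $\epsilon$.
\end{thm}

A fibre with coefficient $1-\epsilon$ in $B$ shows that no better order is possible.

Here is an outline of the proof of Theorem \ref{t-main}. We descend from $X$ to $W$ along Mori fibre spaces with terminal fibres. The same reduction is used in \cite{BDY}, and a similar one in \cite{O1}. A step of relative dimension $k$ replaces $\epsilon$ by a multiple of $\epsilon^{k+1}$. To show this we follow \cite{B23} in passing to a bounded complement and a toroidal model. We then use Diophantine approximation, as in the toric setting of \cite{AB}. The device of reading off discrepancies from the roots of a polynomial is taken from \cite{BDY}.

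On $W$ there is no bounded polarisation, and the argument becomes local. We make $E$ the whole fibre. If $\mu(D)/m$ were large, then a very small decrease in the coefficient of $E$ would turn a non-klt pair into one with log discrepancies bounded away from zero. We show that this is impossible. This step, which proves (2), uses two recent results: the bound on denominators of moduli parts \cite{HLS}, and the existence of uniform Cartier sections \cite{O1}. Both are preprints, and we quote them in \ref{s-recent}. Part (1) and Theorem \ref{t-linear} do not use them.

\section{Preliminaries}

\subsection{Divisors over a fibration}
We use the standard language of pairs and of the LMMP, as in \cite{B16}. In a \emph{sub-pair} the boundary may have negative coefficients. The log discrepancy is denoted by $a(E,X,B)$, and $\epsilon$-lc means that it is at least $\epsilon$ for all $E$.

Let $X\bir Z$ be dominant and let $E$ be a prime divisor over $X$. If $\ord_E$ is trivial on $\C(Z)$, we call $E$ \emph{horizontal}. Otherwise it restricts to $m_E\ord_D$ for a prime divisor $D$ over $Z$ and a positive integer $m_E$. We then say that $E$ \emph{lies over $D$ with multiplicity $m_E$}.

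Let $(X,B)$ be a klt sub-pair and $X\to Z$ a contraction with $K_X+B\sim_\R0/Z$. Put
$$
t_D=t_D(X,B)=\min\left\{\frac{a(E,X,B)}{m_E}\ \Big|\ E \text{ lies over } D\right\}>0.
$$
This is the lc threshold of the pullback of $D$ over the generic point of $D$, and it is attained on a log resolution. A divisor $E$ attaining it \emph{computes} $t_D$. The coefficient of $D$ in the discriminant b-divisor is $1-t_D$. Note that $t_D$ is a concave function of $B$.

\subsection{Pluricanonical forms}
For a non-zero rational $l$-canonical form $\theta$ on $X$, put
$$
A_\theta(E)=1+\tfrac1l\ord_E\theta .
$$
If $l(K_X+B)\sim 0$, then there is $\theta$ with $\Div\theta=-lB$, and $a(E,X,B)=A_\theta(E)$ for all $E$. Suppose that $\theta$ comes from a subfield of finite index, on which $\ord_E$ restricts to $e\ord_{E'}$. Then $A_\theta(E)=eA_\theta(E')$ by the ramification formula.

\subsection{Choosing the moduli part}
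The next lemma is the argument of Ambro that is also used in \cite{B16}.

\begin{lem}\label{l-moduli}
Let $f\colon (X,B)\to Z$ be a log Calabi-Yau fibration with $B$ rational. Then there is a $\Q$-divisor $M_Z\ge0$ such that $K_X+B\sim_\Q f^*(K_Z+B_Z+M_Z)$ and
$$
\tfrac12t_D\le a(D,Z,B_Z+M_Z)\le t_D
$$
for every prime divisor $D$ over $Z$.
\end{lem}
\begin{proof}
We apply \cite[Theorem 2.7]{A04} and \cite[Theorem 3.3]{A05} to a compactification. Their singularity and effectivity assumptions concern only the generic fibre. We get a resolution $Z'\to Z$ such that $t_D=a(D,Z',B_{Z'})$ for all $D$, and $M_{Z'}$ is $\Q$-linearly equivalent to the pullback of a nef and big divisor.

Thus $M_{Z'}\sim_\Q A_j+\frac1jG$ for all large $j$, with $A_j$ semi-ample and $G\ge0$ fixed. Taking $j$ large and $A_j\ge 0$ general, we get a representative $M_{Z'}\ge0$ such that $(Z',B_{Z'}+2M_{Z'})$ is a klt sub-pair. Let $M_Z$ be its pushdown. The inequalities follow, since $K_{Z'}+B_{Z'}+M_{Z'}$ is the pullback of $K_Z+B_Z+M_Z$.
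\end{proof}

\subsection{Cutting down to a curve}\label{s-curve}
Let $(X,B)\to Z$ be an $\epsilon$-lc log Calabi-Yau fibration and $D$ a prime divisor over $Z$. Choose a smooth model $Z'$ containing $D$. Choose a birational modification $X'\to X$ which maps to $Z'$ and has the same generic fibre, and let $B'$ be the crepant pullback of $B$. Fix a log resolution of $B'$ together with the pullback of $D$. Shrink $Z'$ so that, on this resolution, all vertical components of these divisors map onto $D$.

Now restrict to a general complete intersection curve in $Z'$, and let $z$ be a point where it meets $D$. By Bertini, the restricted divisors still have simple normal crossings, with the same coefficients. So we get an $\epsilon$-lc sub-pair over a smooth curve with $t_z=t_D$. Its log canonical divisor is relatively trivial, and its log general fibres are log general fibres of $(X,B)\to Z$.

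\subsection{Models with an irreducible fibre}
We will use the following standard construction twice.

\begin{lem}\label{l-isolate}
Let $X\to Z$ be a contraction and $D$ a prime divisor on $Z$. Let $(X,B)$ be a klt sub-pair with $B$ rational, $K_X+B\sim_\Q0/Z$, and $B\ge 0$ on the generic fibre. Let $E$ lie over $D$, with $a(E,X,B)\le1$. After shrinking $Z$ around the generic point of $D$, there is a $\Q$-factorial log Calabi-Yau fibration $(V,B_V)\to Z$ such that
\begin{itemize}
\item $(V,B_V)$ is crepant birational to $(X,B)$ over $Z$,
\item the generic fibres of $V$ and $X$ are isomorphic in codimension one,
\item the pullback of $D$ to $V$ is $m_EE$.
\end{itemize}
\end{lem}
\begin{proof}
Take a log resolution $U\to X$ on which $E$ appears, and let $B_U$ be the crepant pullback of $B$. Shrink $Z$ so that it is smooth, and so that all vertical components of $B_U$ and of the pullback of $D$ map onto $D$. We may assume that these, together with the horizontal part of $B_U$ and the exceptional divisors, have simple normal crossings.

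Choose a $\Q$-divisor $G\ge0$ such that $B_U+G$ has coefficients in $[0,1)$, and such that $\Supp G$ consists exactly of the horizontal exceptional divisors and the components over $D$ other than $E$. Then $K_U+B_U+G\sim_\Q G/Z$, so an LMMP on this divisor contracts only components of $G$.

Run the LMMP first over $X$. It terminates by \cite{BCHM}, and it contracts the horizontal part of $G$ by the negativity lemma. What remains of $G$ is very exceptional over $Z$, because it does not contain $E$. By \cite[Theorem 1.8]{B12}, an LMMP over $Z$ now contracts all of it. Let $V$ be the output and $B_V$ the pushdown of $B_U$. The map is crepant because $K_U+B_U\sim_\Q0/Z$.
\end{proof}

\subsection{The essential multiplicity}\label{s-mu}
We call a log Calabi-Yau fibration $g\colon (W,B_W)\to Z$ \emph{$K$-trivial} if $B_W$ is a vertical $\Q$-divisor and the general fibres have canonical singularities. We allow $\dim W=\dim Z$.

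In this situation there is an $l$-canonical form $\theta$ with $\Div\theta=-lB_W+lg^*L$, for some $l$ and some $\Q$-Cartier divisor $L$. For $E$ lying over $D$,
$$
\frac{a(E,W,B_W)}{m_E}=\frac{A_\theta(E)}{m_E}-\ord_DL .
$$
On a resolution of the generic fibre, $\theta$ gives a regular pluricanonical form. The Kodaira dimension is zero, so this form is unique up to powers and factors from $\C(Z)$. Such changes add a constant to $A_\theta(E)/m_E$. Hence the set of divisors computing $t_D(W,B_W)$ depends only on $D$ and $\C(W)/\C(Z)$. These are the divisorial points of the essential skeleton of \cite{KS}, see also \cite{NX}. We define
$$
\mu(D)=\min\{m_E\mid E \text{ computes } t_D(W,B_W)\}.
$$
For an arbitrary log Calabi-Yau fibration, we define $\mu(D)$ using a $K$-trivial model of its MRC quotient over $Z$. Such a model exists by Proposition \ref{p-tower}, applied to a rational approximation of $B$. If the fibres are rationally connected, then $W$ is birational to $Z$ and $\mu(D)=1$.

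\subsection{Two recent theorems}\label{s-recent}
The following is \cite[Theorems 1.6(i) and 1.8(ii)]{HLS}. Uniform bounds of this kind were first obtained by OpenAI; see \cite{O2} and the account in \cite[\S1]{HLS}.

\begin{thm}\label{t-index}
For each $n$ there is a natural number $N$ with the following property. Let $g\colon (V,B_V)\to Z$ be a log Calabi-Yau fibration of relative dimension $n$, with $B_V$ a vertical $\Q$-divisor and with discriminant $B_Z$. Then there are a rational function $\psi$ and a $\Q$-Cartier divisor $L$ such that
$$
K_V+B_V+\tfrac1N\Div\psi=g^*L
$$
and $N(L-K_Z-B_Z)$ is integral.
\end{thm}

The second result is the main theorem of \cite{O1}, for the identity morphism. It was conjectured by Birkar and Shokurov.

\begin{thm}\label{t-cartier}
For each $e\ge1$ and $\epsilon>0$ there is $\tau>0$ with the following property. Let $(V,\Delta)$ be an $\epsilon$-lc pair of dimension $e$ with $\Delta$ rational, and let $x\in V$ be a closed point. Then, on some neighbourhood of $x$, there is a Cartier divisor $H\ge 0$ passing through $x$ such that $(V,\Delta+\tau H)$ is lc.
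\end{thm}

\section{Descending to the MRC quotient}

The aim of this section is the following reduction.

\begin{prop}\label{p-tower}
For each $d$ there is $c_1>0$ with the following property. Let $(X,B)\to Z$ be an $\epsilon$-lc log Calabi-Yau fibration of relative dimension $d$, with $B$ rational and $\epsilon\le1$. Then the MRC quotient of $X$ over $Z$ has a $K$-trivial model $(W,B_W)\to Z$ such that
\begin{itemize}
\item $(W,B_W)$ is $c_1\epsilon^{2^r}$-lc,
\item if $E$ over $X$ lies over a divisor $E'$ over $W$ with multiplicity $e$, then $a(E,X,B)\ge e\,a(E',W,B_W)$.
\end{itemize}
\end{prop}

It follows by iterating the case of terminal Fano fibres.

\begin{prop}\label{p-fano}
For each $k\ge1$ there is $c_2\in(0,1]$ with the following property. Let $(X,B)\to Z$ be an $\epsilon$-lc log Calabi-Yau fibration, with $B$ rational and $\epsilon\le1$, whose general fibres are terminal Fano varieties of dimension $k$. Then $t_D\ge c_2\epsilon^{k+1}$ for every prime divisor $D$ over $Z$.
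\end{prop}

We first find toric coordinates of bounded degree at an lc place. In the next lemma $Z$ is a smooth curve, $K=\C(Z)$, and $\pi$ is a local parameter at a closed point $z\in Z$. An $l$-canonical form $\theta$ of the total space is also regarded as the form $\theta/(d\pi)^l$ on the generic fibre.

\begin{lem}\label{l-chart}
For each $C_0$ there is $C$ with the following property. Assume that
\begin{itemize}
\item $F\subset\PP^s_K$ is a geometrically integral variety of dimension $k$,
\item $\Sigma\subset F$ is a reduced divisor, and $s,\deg F,\deg\Sigma\le C_0$,
\item $\theta$ is a rational $l$-canonical form of $K(F)/\C$ with no poles on $F_{\rm sm}\setminus\Sigma$,
\item $A_\theta(E)\ge0$ whenever $E$ is horizontal or lies over $z$,
\item $T$ lies over $z$ and $A_\theta(T)=0$.
\end{itemize}
Then:
\begin{enumerate}
\item There are $x_1,\dots,x_k\in K(F)$, each a quotient of homogeneous polynomials of degree at most $C$, such that the form
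$$
\omega=\frac{d\pi}{\pi}\wedge\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_k}{x_k}
$$
is non-zero and $A_\omega(T)=0$.
\item There is $T'$ lying over $z$ with $A_\theta(T')=0$ and $m_{T'}\le C$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Step 1.} The couple $(F,\Sigma)$ is a $K$-point of a projective Hilbert scheme over $\C$ which depends only on $C_0$. Let $S$ be an integral closed subvariety of this scheme. By Noetherian induction, it suffices to find a dense open $S^\circ\subset S$ and a constant $C$ that works for the $K$-points of $S^\circ$. We may assume that the universal family $\mathcal F\to S$ has geometrically integral generic fibre. Otherwise some dense open subset contains no relevant point.

By \cite[Theorem 2.1]{AK}, there are modifications $\mathcal U\to\mathcal F$ and $S'\to S$, and a toroidal morphism $(\mathcal U,\mathcal D)\to(S',\mathcal D')$ of projective log smooth pairs. We can arrange that $\mathcal D$ contains the preimages of the universal divisor and of the non-smooth locus of $\mathcal F\to S$. This morphism is log smooth, so its sheaf of relative log differentials is locally free. Cover $\mathcal U$ by finitely many open charts on which this sheaf has a basis $dx_1/x_1,\dots,dx_k/x_k$, where each $x_i$ is a unit or a local equation of a component of $\mathcal D$.

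Write each of these finitely many functions as a quotient of homogeneous polynomials over $\C(S)$. Choose $S^\circ$ so that these expressions specialise to every fibre over $S^\circ$. Shrinking it, we can identify $S^\circ$ with an open subset of $S'\setminus\mathcal D'$, over which the fibres of $\mathcal U$ are geometrically integral and map birationally to those of $\mathcal F$.

\emph{Step 2.} A $K$-point of $S^\circ$ extends to a morphism $Z\to S'$. After shrinking $Z$ around $z$, it maps $Z\setminus\{z\}$ into $S^\circ$. So it is a morphism of log schemes $(Z,z)\to(S',\mathcal D')$. Let $(V,D_V)$ be the base change of $(\mathcal U,\mathcal D)$ in the category of fine saturated log schemes. It is proper and log smooth over $(Z,z)$, hence toroidal \cite{K}. Its generic fibre is birational to $F$, and $D_V$ contains the fibre over $z$. The pair $(V,D_V)$ is lc, and on the preimage of a chart the corresponding form $\omega$ generates $K_V+D_V$.

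Take a chart whose preimage contains the generic point of the centre of $T$, and write $\theta=\varphi\,\omega^l$ there. Along each component of $D_V$, the form $\theta$ has a pole of order at most $l$, because $A_\theta\ge0$. After shrinking $Z$ it has no other poles, by the choice of $\mathcal D$. So $\varphi$ is regular, and both terms on the right of
$$
0=A_\theta(T)=\tfrac1l\ord_T\varphi+A_\omega(T)
$$
are non-negative. Hence both vanish. This proves (1).

\emph{Step 3.} Let $T'$ be a component of the fibre of $V$ over $z$ which contains the centre of $T$. Since $\ord_T\varphi=0$, we have $\ord_{T'}\varphi=0$, so $A_\theta(T')=0$.

Locally, the toroidal morphism of Step 1 is given by one of finitely many integer matrices $J$. The orders at $z$ of the pullbacks of the components of $\mathcal D'$ form an integer vector $y$. In the resulting toric description of $V$, the divisor $T'$ corresponds to a vertex of the polyhedron $\{w\ge0\mid Jw=y\}$, and $m_{T'}$ is the common denominator of the coordinates of this vertex. By Cramer's rule, $m_{T'}$ divides a non-zero minor of $J$, or equals $1$. This proves (2).
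\end{proof}

\begin{proof}[Proof of Proposition \ref{p-fano}]
\emph{Step 1.} By \ref{s-curve}, we may assume that $Z$ is a smooth curve and $D=z$, provided we allow $B$ to have negative vertical coefficients. We shrink $Z$ around $z$ freely. Let $f$ denote the morphism and $F$ its generic fibre, and keep the notation $K,\pi$ from above. Put $t=t_z$ and let $T$ compute it. In this proof, ``bounded'' means bounded in terms of $k$ only.

By \cite[Theorem 1.1]{B21}, a bounded multiple of $-K_F$ embeds $F$ in some $\PP^s_K$, with $s$ and $\deg F$ bounded.

\emph{Step 2.} We make $T$ an lc place of a bounded complement. Apply Lemma \ref{l-isolate} to $T$ and $B+(t-\gamma)f^*z$, where $\gamma>0$ is small and rational. We get a model $V$ whose fibre over $z$ is supported on $T$. It is of Fano type over $Z$, because its klt Calabi-Yau boundary is big over $Z$. The crepant transform $\Theta$ of $B+tf^*z$ satisfies $\Theta\ge T$, the pair $(V,\Theta)$ is lc, and $K_V+\Theta\sim_\Q0/Z$.

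Run an MMP over $Z$ on $-(K_V+T)\sim_\Q\Theta-T\ge0$. It ends with a Fano type model $V'$ on which $-(K_{V'}+T)$ is nef over $Z$. The divisor $T$ survives, as it is the whole fibre, and $(V',T)$ is lc because $(V',\Theta_{V'})$ is. By \cite[Theorem 1.8]{B19}, $K_{V'}+T$ has an $n$-complement over $z$ with $n$ bounded. Since the MMP is $-(K_V+T)$-negative, the crepant transform $\Lambda$ of this complement on $V$ satisfies $\Lambda\ge T$. So $(V,\Lambda)$ is lc and $n(K_V+\Lambda)\sim0$.

Let $\theta$ be an $n$-canonical form with $\Div\theta=-n\Lambda$. The generic fibre of $V$ is isomorphic to $F$ in codimension one. So the polar divisor of $\theta$ on $F$ belongs to $|-nK_F|$, and has bounded degree. Lemma \ref{l-chart}(1) gives $x_1,\dots,x_k$ of bounded degree with $A_\omega(T)=0$. They are algebraically independent over $K$ because $\omega\neq0$. By B\'ezout, the degree $e=[K(F):K(x_1,\dots,x_k)]$ is bounded.

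\emph{Step 3.} For $u\in\Q^k$, let $v_u$ be the valuation of $K(x_1,\dots,x_k)$ given by
$$
v_u\Big(\sum c_\alpha x^\alpha\Big)=\min_\alpha\big(\ord_zc_\alpha+\langle\alpha,u\rangle\big).
$$
Up to scaling, these are exactly the lc places over $z$ of the log smooth pair on $Z\times(\PP^1)^k$ defined by the poles of $\omega$. So a divisor $E$ over $X$ lying over $z$ has $A_\omega(E)=0$ if and only if $\frac1{m_E}\ord_E$ extends some $v_u$. Every extension of $v_u$ to $K(F)$ is of this form. In particular, $\frac1{m_T}\ord_T$ extends $v_{u_0}$ for some $u_0$.

Choose an $l$-canonical form $\sigma$ with $\Div\sigma=-lB$, where $l$ need not be bounded. Write $\sigma=\varphi\,\omega^l$. If $w=\frac1{m_E}\ord_E$ extends $v_u$, then
$$
a(E,X,B)=A_\sigma(E)=m_E\,\frac{w(\varphi)}{l}.
$$
Let $h(u)$ be the minimum of $w(\varphi)/l$ over the extensions $w$ of $v_u$. Then $h(u_0)\le t$.

\emph{Step 4.} We show that $h$ has a bounded Lipschitz constant. Let $\Gamma$ be the reduced divisor of zeros and poles of the $x_i$ on $F$. Its degree is bounded. On $F$ we have $\Div\sigma\le0$ and $\Div\omega\ge-\Gamma$, so $\Div\varphi\le l\Gamma$. Hence, if $\varphi\notin K$, the members of the pencil defined by $\varphi$ have degree at most $l\deg\Gamma$.

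Let
$$
P=P_0y^\nu+P_1y^{\nu-1}+\dots+P_\nu,\qquad P_j\in K[x_1,\dots,x_k],
$$
be the irreducible polynomial with $P(x,\varphi)=0$. If $P$ involves $x_i$, then $\varphi$ and the $x_j$ with $j\ne i$ define a generically finite map on $F$, whose degree is at least $\deg_{x_i}P$. By B\'ezout this degree is at most $C_1l$, with $C_1\ge 1$ bounded. So $u\mapsto v_u(P_j)$ is Lipschitz with constant $kC_1l$ for the sup norm, whenever $P_j\ne0$.

The numbers $w(\varphi)$ are the valuations of the roots of $P$ in $y$. The Newton polygon therefore gives
$$
h(u)=\min_{j\ge1,\ P_j\neq0}\frac{v_u(P_j)-v_u(P_0)}{jl}.
$$
Thus $h$ is Lipschitz with the bounded constant $\lambda=2kC_1$.

\emph{Step 5.} Put $Q=\lceil2e\lambda/\epsilon\rceil$. By Dirichlet's theorem, there are an integer $1\le q\le Q^k$ and a vector $p\in\Z^k$ with $|qu_0-p|\le1/Q$. Let $u=p/q$, and let $w=\frac1{m_E}\ord_E$ be an extension of $v_u$ attaining $h(u)$. The values of $v_u$ lie in $\frac1q\Z$, and the ramification index of $w$ is at most $e$. So $m_E\le eq$. Therefore
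$$
\epsilon\le a(E,X,B)=m_Eh(u)\le eq\Big(t+\frac{\lambda}{qQ}\Big)\le eQ^kt+\frac\epsilon2 .
$$
Hence $t\ge\epsilon/(2eQ^k)\ge c_2\epsilon^{k+1}$ for some $c_2$ depending only on $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-tower}]
By \cite[Corollary 1.4.3]{BCHM}, we can replace $(X,B)$ with a crepant model on which $B\ge0$ and $X$ is $\Q$-factorial and terminal. Suppose that $d=0$, or that $K_X$ is pseudo-effective over $Z$. Then $B$ is vertical, so $(X,B)\to Z$ is $K$-trivial, and we stop.

Otherwise, by \cite{BCHM}, an LMMP on $K_X$ over $Z$ ends with a Mori fibre space $X'\to Y/Z$. Its general fibres are terminal Fano varieties of some dimension $k\ge1$. The pair $(X',B')$, where $B'$ is the pushdown of $B$, is crepant to $(X,B)$. Apply Proposition \ref{p-fano} and Lemma \ref{l-moduli} to $(X',B')\to Y$. We get a $\frac12c_2\epsilon^{k+1}$-lc log Calabi-Yau fibration $(Y,\Delta_Y)\to Z$ with $\Delta_Y$ rational. If $E$ lies over a divisor $E'$ over $Y$ with multiplicity $e$, then
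$$
a(E,X,B)\ge e\,t_{E'}(X',B')\ge e\,a(E',Y,\Delta_Y).
$$

Now repeat the argument with $(Y,\Delta_Y)$. After steps of relative dimensions $k_1,\dots,k_j$, we reach a $K$-trivial fibration $(W,B_W)\to Z$. The inequalities above compose to give the second assertion.

The general fibres of $X\bir W$ are rationally connected by \cite{Zh} and \cite{GHS}, and those of $W\to Z$ are not uniruled. So $W$ is the MRC quotient and $\sum k_i=r$. Finally $j\le d$ and $\prod(k_i+1)\le2^r$, which gives the first assertion.
\end{proof}

\section{Bounding the essential multiplicity}

We now treat $K$-trivial fibrations. No polarisation is assumed.

\begin{prop}\label{p-mu}
For each $n$ there is $C_2$ with the following property. Let $(W,B_W)\to Z$ be a $K$-trivial fibration of relative dimension $n$. Let $E$ lie over a prime divisor $D$ over $Z$, with $a(E,W,B_W)\le1$. Then $\mu(D)\le C_2m_E$.
\end{prop}

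The proof rests on a local gap statement.

\begin{lem}\label{l-gap}
For natural numbers $e,N$ there is $\eta>0$ with the following property. Let $V$ be a $\Q$-factorial variety, $E$ a reduced divisor on $V$, and $0<s\le b\le1$ rational numbers with $Nb\in\Z$. Assume that
\begin{itemize}
\item $(V,bE)$ is lc and has an lc centre of codimension at most $e$,
\item $(V,(b-s)E)$ is $\frac1N$-lc.
\end{itemize}
Then $s\ge\eta$.
\end{lem}
\begin{proof}
Cutting with general hyperplanes, we may assume that $\dim V\le e$ and that some closed point $x$ is an lc centre of $(V,bE)$. Both $K_V$ and $E$ remain $\Q$-Cartier. By Theorem \ref{t-cartier}, after shrinking $V$ around $x$, there is a Cartier divisor $H\ge0$ through $x$ such that $(V,(b-s)E+\tau H)$ is lc. Here $\tau>0$ depends only on $e,N$.

Let $\beta$ be the lc threshold of $E$ with respect to $(V,\tau H)$. Then $\beta\ge b-s$. On the other hand, an lc place of $(V,bE)$ with centre $x$ has positive order on $H$. So $(V,bE+\tau H)$ is not lc, and $\beta<b$.

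The coefficients of $\tau H$ lie in the finite set $\tau\Z\cap[0,1]$. By \cite[Theorem 1.1]{HMX14}, $\beta$ belongs to an ACC set depending only on $e,N$. Since $b$ takes only finitely many values, $b-\beta\ge\eta$ for some $\eta>0$ depending only on $e,N$. Hence $s\ge\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-mu}]
\emph{Step 1.} Write $m=m_E$, $\mu=\mu(D)$ and $t=t_D(W,B_W)$. We may assume that $\mu>m$, so that $n\ge 1$. Pass to a smooth model of $Z$ containing $D$, and to a crepant model of $W$ over it with the same generic fibre. We shrink the new base around the generic point of $D$ freely.

Lemma \ref{l-isolate} gives a $\Q$-factorial crepant model $g\colon(V,b_0E)\to Z$ with $g^*D=mE$ and $b_0\ge0$. Put $b=b_0+tm$. Then $(V,bE)$ is lc, and $0<b\le 1$ because $t>0$. Its lc places over $D$ are exactly the divisors computing $t$. Their centres dominate $D$, so they have codimension at most $n+1$.

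\emph{Step 2.} We claim that $N(K_V+bE)$ is Cartier, where $N$ is given by Theorem \ref{t-index}. That theorem, applied to $(V,b_0E)$, gives
$$
K_V+bE+\tfrac1N\Div\psi=g^*(L+tD).
$$
The coefficient of $D$ in the discriminant is $1-t$. So the coefficient of $D$ in $N(L+tD)$ is an integer. After shrinking $Z$, this divisor is Cartier, and the claim follows. In particular, $Nb\in\Z$, and all log discrepancies of $(V,bE)$ lie in $\frac1N\Z$.

\emph{Step 3.} Put $s=\frac{m}{N\mu}$, so that $s<\frac1N\le b$. For $E'$ lying over $D$ we have $\ord_{E'}E=m_{E'}/m$, and hence
$$
a(E',V,(b-s)E)=a(E',V,bE)+\frac{m_{E'}}{N\mu}.
$$
If the first term on the right is positive, it is at least $\frac1N$ by Step 2. If it is zero, then $E'$ computes $t$, so $m_{E'}\ge\mu$ and the second term is at least $\frac1N$. Horizontal divisors have log discrepancy at least $1$, because $B_W$ is vertical and the generic fibre of $W$ is canonical.

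Fix a log resolution of $(V,E)$, and shrink $Z$ so that all its vertical exceptional divisors lie over $D$. Then every coefficient of the crepant pullback of $(b-s)E$ is at most $1-\frac1N$. So $(V,(b-s)E)$ is $\frac1N$-lc.

Lemma \ref{l-gap}, with $e=n+1$, gives $s\ge\eta$. That is, $\mu\le m/(N\eta)$. We can take $C_2=\max\{1,1/(N\eta)\}$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{t-main}]
First let $B$ be rational, and take $(W,B_W)$ as in Proposition \ref{p-tower}. Let $E$ over $X$ lie over $D$. Then $E$ lies over some $E'$ over $W$, with some multiplicity $e$, and
\begin{equation}\label{e-compare}
m_E=e\,m_{E'},\qquad a(E,X,B)\ge e\,a(E',W,B_W).\tag{$*$}
\end{equation}
Hence $t_D(X,B)\ge t_D(W,B_W)$. By definition, $t_D(W,B_W)$ is computed by a divisor $E_0$ of multiplicity $\mu(D)$. Thus
$$
t_D(X,B)\ge\frac{a(E_0,W,B_W)}{\mu(D)}\ge\frac{c_1\epsilon^{2^r}}{\mu(D)},
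$$
and Lemma \ref{l-moduli} gives (1).

If $a(E,X,B)\le1$, then \eqref{e-compare} gives $a(E',W,B_W)\le1$ and $m_{E'}\le m_E$. So (2) follows from Proposition \ref{p-mu}, with $n=d-r$.

Now let $B$ be real. As in the proof of \cite[Theorem 1.3]{B16}, write $B=\sum\alpha_iB^i$ as a convex combination of rational boundaries. We can arrange that $\Supp B^i=\Supp B$, that $K_X+B^i\sim_\Q0/Z$, and that $(X,B^i)$ is $\frac\epsilon2$-lc. The numbers $r$ and $\mu(D)$ do not depend on the boundary.

Choose $M_Z^i\ge0$ by the rational case, and put
$$
M_Z=\sum\alpha_i(B_Z^i+M_Z^i)-B_Z .
$$
This represents the moduli part. It is effective, because the concavity of $t_D$ gives $\sum\alpha_iB_Z^i\ge B_Z$. Log discrepancies are affine in the boundary, so (1) holds after dividing $c$ by $2^{2^d}$. Finally, if $a(E,X,B)\le1$, then $a(E,X,B^i)\le1$ for some $i$. This gives (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-fibres}]
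Each component satisfies $m_it\le a(E_i,X,B)\le1$. In particular $t\le 1/m$, and Theorem \ref{t-main}(2) gives $\mu(D)\le m/c$. Since $M_Z\ge0$, part (1) gives
$$
t\ge a(D,Z,B_Z+M_Z)\ge \frac{c^2\epsilon^{2^r}}{m}.
$$
Take $c'=c^2$. The bound on $m_i/m$ follows from $m_i\le1/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-linear}]
We may assume that $d\ge1$. The approximation above preserves the support of $B$, so we may assume that $B$ is rational. By Lemma \ref{l-moduli} and \ref{s-curve}, it is enough to bound $t=t_z$ when $Z$ is a curve and $B$ is allowed negative vertical coefficients. Let $\theta$ be a pluricanonical form defining the log discrepancies of $(X,B+tf^*z)$ near $z$.

Let $F$ now be the generic fibre and $U\to F$ a log resolution. Let $\Sigma_U$ be the reduced divisor made of the exceptional divisors and the birational transform of $\Supp B_F$. As in \cite[\S3]{B16}, the divisor $K_U+\Sigma_U$ is big, because $(F,B_F)$ is klt and $B_F$ is big. Since $K_F\sim_\Q-B_F$,
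$$
\vol(K_U+\Sigma_U)\le\vol(K_F+\Supp B_F)\le\vol(\Supp B_F)\le v.
$$
By \cite[Theorem 1.3]{HMX14}, $|l(K_U+\Sigma_U)|$ is birational for some $l$ depending only on $d$. Taking $U$ high enough, we may assume that its moving part is free. It maps $U$ onto a variety $F'\subset\PP^s_K$, with $\deg F'\le l^dv$ and $s<\deg F'+d$. By \cite[Lemma 3.2]{HMX13}, the divisorial part $\Sigma$ of the image of $\Sigma_U$ has degree bounded in terms of $d,v$.

The form $\theta$ has no poles on $F'_{\rm sm}\setminus\Sigma$. So Lemma \ref{l-chart}(2) gives a divisor $T'$ computing $t$ with $m_{T'}\le C$, where $C$ depends only on $d,v$. Hence
$$
t=\frac{a(T',X,B)}{m_{T'}}\ge\frac{\epsilon}{C}.
$$
In the setting of \cite[Theorem 1.3]{B16}, $B_F$ is big because $F$ is of Fano type, and $\vol(\Supp B_F)$ is bounded by \cite[Lemma 2.9]{B16}. This gives the last assertion.
\end{proof}

\begin{exa}\label{e-sharp}
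We show that the dependence on $\epsilon$ and on the multiplicity is optimal. The toric part is a variant of examples of Ambro \cite{A16} and Chen \cite{C23}.

Fix integers $r\ge0$ and $q\ge2$. Put $u_1=q$, $u_{i+1}=u_i(u_i+1)$, and $u=u_{r+1}$. Then $u\ge q^{2^r}$ and $\sum_{i=1}^r\frac1{u_i+1}=\frac1q-\frac1u$. Let $e_0,\dots,e_r$ be the standard basis of $\Z^{r+1}$. On the half-space $n_0\ge0$, define the convex function
$$
\alpha(n)=\frac1q\max\Big\{-n_1,\ \dots,\ -n_r,\ \ n_0+\sum_{i=1}^r\frac{u}{u_i+1}\,n_i\Big\}.
$$
It is at least $\frac1q$ at each non-zero lattice point. Indeed, either some $n_i\le-1$, or all $n_i\ge0$ and the last entry is at least $1$.

Let $w=-q(e_1+\dots+e_r)$. The set $\{\alpha\le1\}$ is the lattice simplex with vertices $w$, $w+ue_0$, and $w+(u_i+1)e_i$ for $1\le i\le r$. Take the fan of cones over its facets not containing the origin, and subdivide it at $e_0$. This defines a toric contraction $Y\to\A^1$. Since $\alpha(e_0)=\frac1q$, we have $\alpha\le1$ on all primitive ray generators. So $\alpha$ is the log discrepancy function of a toric $\frac1q$-lc pair $(Y,\Delta)$. By convexity, $-(K_Y+\Delta)$ is semi-ample over $\A^1$.

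The fibre over $0$ has a reduced component, given by $e_0$. The point $w+ue_0$ shows that its lc threshold is at most $\frac1u$. Adding to $\Delta$ a general member of the $\Q$-linear system of $-(K_Y+\Delta)$ gives the example for $d=r$, with $\epsilon=\frac1q$.

For $d>r$, let $A$ be an abelian variety of dimension $d-r$, and let $m\ge1$. Let the group $G$ of $m$-th roots of unity act on $Y$ through the one-parameter subgroup $e_0$, and faithfully on $A$ by translations. The diagonal action is free. Put
$$
X=(Y\times A)/G\longrightarrow Z=\A^1/G .
$$
Complete the image of $\Delta\times A$ as before, to get a $\frac1q$-lc boundary $B$ with $K_X+B\sim_\Q0/Z$. The smallest multiplicity in the fibre over $0$ is $m$. The MRC quotient is $(\A^1\times A)/G$, so $\mu(0)=m$ as well. Finally
$$
t_0\le\frac1{mu}\le\frac{\epsilon^{2^r}}{m}.
$$
\end{exa}

\begin{rem}\label{r-necessary}
The factor $\mu(D)$ is needed for every MRC quotient $W\to Z$, and not just in special examples. By \cite{HX}, near the generic point of $D$ we can choose the model $W$ so that it has canonical singularities and $K_W\sim_\Q0/Z$. Then $t_D(W,0)\ge1/\mu(D)$. If $m$ is any multiplicity in the fibre over $D$, then $t_D(W,0)\le1/m$. Together with Proposition \ref{p-mu}, this gives
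$$
\frac{\mu(D)}{C_2}\le m\le\mu(D)
\qquad\text{and}\qquad
\frac1{\mu(D)}\le t_D(W,0)\le\frac{C_2}{\mu(D)} .
$$
So, up to a bounded factor, $\mu(D)$ is the multiplicity of any component of the fibre of a relative minimal model of $W$. Moreover, for a class of such minimal models of fixed relative dimension, the coefficients of $B_Z$ are bounded away from $1$ exactly when $\mu$ is bounded on the prime divisors of $Z$.
\end{rem}

\begin{rem}\label{r-open}
One would like to drop the condition $a(E,X,B)\le1$ from Theorem \ref{t-main}(2). Then $\mu(D)$ would be bounded, for all $D$ at once, in terms of $d$ and the degree of any multisection. Conjecture \ref{c-sh} would follow for every log Calabi-Yau fibration with a rational section. We do not prove this. Our argument needs the condition in order to make $E$ the whole fibre of a pair with effective boundary. When $X$ is singular, a section need not give a fibre component of small multiplicity.
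\end{rem}

\begin{thebibliography}{99}

\bibitem{AK} D. Abramovich, K. Karu; \emph{Weak semistable reduction in characteristic 0.} Invent. Math. 139 (2000).

\bibitem{AB} V. Alexeev, A. Borisov; \emph{On the log discrepancies in toric Mori contractions.} arXiv:1208.3271.

\bibitem{A04} F. Ambro; \emph{Shokurov's boundary property.} J. Differential Geom. 67 (2004).

\bibitem{A05} F. Ambro; \emph{The moduli b-divisor of an lc-trivial fibration.} Compos. Math. 141 (2005).

\bibitem{A16} F. Ambro; \emph{Variation of log canonical thresholds in linear systems.} Int. Math. Res. Not. (2016).

\bibitem{BDY} P. Bie, P. Du, Z. Yu; \emph{Sharp polynomial upper bounds for anticanonical volumes.} arXiv:2610.10537.

\bibitem{B12} C. Birkar; \emph{Existence of log canonical flips and a special LMMP.} Publ. Math. IH\'ES 115 (2012).

\bibitem{B16} C. Birkar; \emph{Singularities on the base of a Fano type fibration.} J. Reine Angew. Math. 715 (2016); arXiv:1210.2658.

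\bibitem{B19} C. Birkar; \emph{Anti-pluricanonical systems on Fano varieties.} Ann. of Math. 190 (2019).

\bibitem{B21} C. Birkar; \emph{Singularities of linear systems and boundedness of Fano varieties.} Ann. of Math. 193 (2021).

\bibitem{B23} C. Birkar; \emph{Singularities on Fano fibrations and beyond.} arXiv:2305.18770.

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. M$^{\rm c}$Kernan; \emph{Existence of minimal models for varieties of log general type.} J. Amer. Math. Soc. 23 (2010).

\bibitem{C22} B. Chen; \emph{Optimal bound for singularities on Fano type fibrations of relative dimension one.} arXiv:2210.08469.

\bibitem{C23} B. Chen; \emph{Effective bound for singularities on toric fibrations.} arXiv:2311.00985.

\bibitem{GHS} T. Graber, J. Harris, J. Starr; \emph{Families of rationally connected varieties.} J. Amer. Math. Soc. 16 (2003).

\bibitem{HMX13} C. Hacon, J. M$^{\rm c}$Kernan, C. Xu; \emph{On the birational automorphisms of varieties of general type.} Ann. of Math. 177 (2013).

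\bibitem{HMX14} C. Hacon, J. M$^{\rm c}$Kernan, C. Xu; \emph{ACC for log canonical thresholds.} Ann. of Math. 180 (2014).

\bibitem{HX} C. Hacon, C. Xu; \emph{Existence of log canonical closures.} Invent. Math. 192 (2013).

\bibitem{HLS} Z. Hu, K. Liu, Y. Shen; \emph{Uniform indices and effective Iitaka fibrations.} arXiv:2612.25064.

\bibitem{K} K. Kato; \emph{Toric singularities.} Amer. J. Math. 116 (1994).

\bibitem{KS} M. Kontsevich, Y. Soibelman; \emph{Affine structures and non-archimedean analytic spaces.} arXiv:math/0406564.

\bibitem{NX} J. Nicaise, C. Xu; \emph{The essential skeleton of a degeneration of algebraic varieties.} arXiv:1307.4041.

\bibitem{O1} OpenAI; \emph{Uniform Cartier sections for Fano type contractions.} Preprint, 25 September 2026, \url{github.com/openai/math}.

\bibitem{O2} OpenAI; \emph{Uniform indices for semi-log-canonical log Calabi--Yau pairs.} Preprint, 5 October 2026, \url{github.com/openai/math}.

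\bibitem{Zh} Q. Zhang; \emph{Rational connectedness of log $\Q$-Fano varieties.} J. Reine Angew. Math. 590 (2006).

\end{thebibliography}

\end{document}
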